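\documentclass[12pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{indentfirst, amsmath, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\dc}{\mathrm{DC}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\codim}{\mathrm{codim}}
\newcommand{\defeq}{\stackrel{\textrm{def}}{=}}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\begin{document}
\title{A nearly quadratic gap between parity decision trees\\
and the communication complexity of XOR functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A parity decision tree for a Boolean function $f$ yields a protocol for the
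XOR function $f(x+y)$ at twice the cost. We prove that such protocols can be far from
optimal. There is an explicit total function whose XOR function has deterministic
communication complexity at most $c$, while its parity decision tree complexity is
$c^{2-o(1)}$. Thus any simulation of protocols by parity decision trees loses an
essentially quadratic factor. We also obtain the same gap for parity certificate
complexity, which refutes a conjecture of Zhang and Shi. For partial functions on
$n$ bits, we show that $n^{o(1)}$ bits of communication can replace $(1-o(1))n$
parity queries.
\end{abstract}

\section{Introduction and summary of results}\label{sec:intro}
\noindent Two parties who hold strings $x$ and $y$ can learn any parity of $x+y$ by
exchanging two bits. For many functions of $x+y$, the best known protocol does nothing
else. This paper asks how much can be saved by sending other messages. We begin with the
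definitions and the known bounds, and then state our results.

We identify $\{0,1\}^n$ with $\F_2^n$. Boolean functions are total unless we say
otherwise, and logarithms are to base $2$. A {\em parity decision tree}~\cite{KM} is a
decision tree whose internal vertices query linear forms over $\F_2$. The least depth of
such a tree computing $f$ is denoted by $D_\oplus(f)$. For an input $z$, let
$C_\oplus(f,z)$ be the least co-dimension of a coset that contains $z$ and on which $f$ is
constant. The {\em parity certificate complexities} $C^0_\oplus(f)$, $C^1_\oplus(f)$ and
$C_\oplus(f)$ are the maxima of $C_\oplus(f,z)$ over the $0$-inputs, the $1$-inputs and
all inputs, respectively. Zhang and Shi~\cite{ZS} proved that for every non-constant $f$,
\begin{equation}\label{eqn:zs}
C_\oplus(f)\le D_\oplus(f)\le C^0_\oplus(f)\,C^1_\oplus(f).
\end{equation}

The {\em XOR function} based on $f$ is $F(x,y)\defeq f(x+y)$. We write $\dc(F)$ for its
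deterministic communication complexity and $N^1(F)$ for its non-deterministic
communication complexity. Simulating a tree query by query gives
\begin{equation}\label{eqn:sim}
\dc(F)\le 2D_\oplus(f).
\end{equation}
Zhang and Shi asked how far this bound can be from the truth. They conjectured that
\begin{equation}\label{eqn:conj}
N^1(F)=\Omega(C^1_\oplus(f)),
\end{equation}
which together with~(\ref{eqn:zs}) would give $D_\oplus(f)=O(\dc(F)^2)$. Hatami, Hosseini
and Lovett~\cite{HHL} later established a polynomial converse to~(\ref{eqn:sim}), namely
\begin{equation}\label{eqn:hhl}
D_\oplus(f)=O(\dc(F)^6).
\end{equation}
This {\em lifting theorem} turns the Log-Rank Conjecture for XOR functions into a question
about Fourier sparsity; see~\cite{Zhang26} for a recent account. If only one message is
allowed, nothing is lost: Montanaro and Osborne~\cite{MO} showed that one-way
communication equals the number of non-adaptive parity queries. For general protocols, we
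know of no published example of a total function for which $D_\oplus(f)$ exceeds $\dc(F)$
by more than a constant factor.

Our main result is that the loss can be nearly quadratic. The error terms below are powers
of
\[\lambda(c)\defeq 2^{\sqrt{\log c\,\log\log c}}=c^{o(1)}.\]

\begin{theorem}\label{thm:depth}
For infinitely many $c$, there is an explicit Boolean function $f$ such that
\[\dc(F)\le c,\qquad C_\oplus(f)\le c,\qquad\textrm{and}\qquad
D_\oplus(f)\ge c^2/\lambda(c)^{O(1)}.\]
\end{theorem}

Hence the exponent in~(\ref{eqn:hhl}) cannot be replaced by any constant below $2$.
By~(\ref{eqn:zs}), the exponent $2$ in Theorem~\ref{thm:depth} is the largest possible for
functions with $C_\oplus(f)\le c$.

The function in Theorem~\ref{thm:depth} has short certificates, and a parity decision tree
merely has trouble finding them. One might hope that a short protocol at least guarantees
short parity certificates. Our second result shows that the same gap occurs already there.

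\begin{theorem}\label{thm:cert}
For infinitely many $c$, there is a Boolean function $f$ such that
\[\dc(F)\le c\qquad\textrm{and}\qquad C^1_\oplus(f)\ge c^2/\lambda(c)^{O(1)}.\]
\end{theorem}

In particular~(\ref{eqn:conj}) is false, and it stays false with the larger quantity
$\dc(F)$ on the left. Every run of a zero-error randomized parity decision tree produces a
parity certificate, so the lower bound applies to the expected cost of those trees as well.

For partial functions no polynomial converse to~(\ref{eqn:sim}) exists. Podolskii and
Sluch~\cite{PS} used covering codes to construct partial functions on $n$ bits that need
roughly $\sqrt n$ parity queries but only $O(\log n)$ bits of communication. We show that
almost all $n$ queries may be needed while the communication is still sub-polynomial.

\begin{theorem}\label{thm:partial}
For infinitely many $n$, there is a partial Boolean function $f$ on $n$ bits with
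$D_\oplus(f)\ge n-n/\lambda(n)^{\Omega(1)}$, such that $F$ has a deterministic one-way
protocol of cost $\lambda(n)^{O(1)}$.
\end{theorem}

All the savings come from hashing modulo $3$. Lubetzky and Stav~\cite{LS} used a change of
characteristic to show that non-linear index codes can beat linear ones. In
Section~\ref{sec:hash} we restate their idea as a promise problem on $x+y$ that is easy for
protocols and hard for parity queries. The obstacle to making this problem total is that
the promise costs as much to check as the problem costs to solve by queries. We get around
it by letting the protocol {\em use} the answers to many instances while it {\em checks}
only logarithmically many. The unchecked answers guide a knockout tournament, and an answer
given on a broken promise can only eliminate a candidate that had already lost.

The tournament is played on a pointer function in the style of G\"o\"os, Pitassi and
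Watson~\cite{GPW}. For Theorem~\ref{thm:cert} we also use the cheat sheets of Aaronson,
Ben-David and Kothari~\cite{ABK}, and an idea of Balodis, Ben-David, G\"o\"os, Jain and
Kothari~\cite{BBGJK}. Those works separate query measures. What is added here is a way to
make such functions easy for protocols while they remain hard for parity queries. We do not
improve the upper bound~(\ref{eqn:hhl}), and we do not settle the Log-Rank Conjecture for
XOR functions.

\section{Hashing modulo three}\label{sec:hash}
\noindent Throughout, Alice holds $x$, Bob holds $y$, and {\em the input} means $z=x+y$. To
{\em read} a bit of $z$, they exchange their shares of it. For a subspace
$V\subseteq\F_2^I$ and $J\subseteq I$, let $V[J]$ be the set of vectors of $V$ supported on
$J$, regarded as a subspace of $\F_2^J$. We will often use the following facts.

\begin{proposition}\label{prop:linear}
Let $V\subseteq\F_2^I$ be a subspace of co-dimension $q$.
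\begin{enumerate}
\item[(1)] For any $J\subseteq I$, the co-dimension of $V[J]$ in $\F_2^J$ is at most $q$.
\item[(2)] The annihilator of the projection of $V$ to $\F_2^J$ is $V^\perp[J]$.
\item[(3)] If $J_1,\dots,J_r$ are pairwise disjoint, the co-dimensions of the projections
of $V$ to $\F_2^{J_1},\dots,\F_2^{J_r}$ sum to at most $q$.
\end{enumerate}
\end{proposition}
\begin{proof}
The $q$ equations defining $V$ also define $V[J]$ inside $\F_2^J$, which gives (1). A
vector supported on $J$ is orthogonal to $V$ exactly when it is orthogonal to the
projection of $V$, which gives (2). The subspaces $V^\perp[J_i]$ have disjoint supports, so
they form a direct sum inside $V^\perp$, and (3) follows from (2).
\end{proof}

We now fix the parameters for the rest of the paper. Let $Q_3$ be a large power of $3$, and
let $Q_2$ be the power of $2$ with $Q_3/2<Q_2<Q_3$. Set
\[t\defeq Q_2Q_3-1,\quad n\defeq t^t,\quad R\defeq t^{2Q_3},\quad
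k\defeq\lceil n/R\rceil,\quad b\defeq\lceil\log n\rceil,\quad m\defeq 2^b.\]
Since $\sqrt t<Q_3<2\sqrt t$ and $\log n=t\log t$, we have
\begin{equation}\label{eqn:params}
b^2\le\lambda(n)\le R\le\lambda(n)^4\qquad\textrm{and}\qquad k\le n\le m<2n.
\end{equation}
We identify $\{0,1\}^b$ with $[m]\defeq\{1,\dots,m\}$.

Index the $n$ coordinates of $\F_2^n$ by the strings in $[t]^t$, and let $\delta(u,v)$ be
the Hamming distance between two such strings. For $p\in\{2,3\}$, let $M_p$ be the
$n\times n$ matrix with $M_p(u,v)=1$ if $Q_p$ divides $\delta(u,v)$, and $M_p(u,v)=0$
otherwise. The next lemma is a standard variant of the construction of Frankl and
Wilson~\cite{FW}; see also Alon~\cite{Alon} and Grolmusz~\cite{Grolmusz}.

\begin{lemma}\label{lm:fw}
The entry-wise product of $M_2$ and $M_3$ is the identity matrix. For $p\in\{2,3\}$, the
rank of $M_p$ over $\F_p$ is at most $R$.
\end{lemma}
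\begin{proof}
A distance divisible by both $Q_2$ and $Q_3$ is a multiple of $t+1$, and so it is $0$. This
proves the first statement. Let $\delta'$ be the remainder of $\delta=\delta(u,v)$ modulo
$Q_p$. By Lucas' Theorem,
\[\sum_{j<Q_p}(-1)^j\binom{\delta}{j}\equiv\sum_{j<Q_p}(-1)^j\binom{\delta'}{j}
=M_p(u,v)\pmod p.\]
The matrix with entries $\binom{\delta(u,v)}{j}$ is a sum of $\binom tj\le t^j$ matrices,
one for each $j$-subset $I\subseteq[t]$. The matrix for $I$ indicates whether $u$ and $v$
differ at every position of $I$, so it has at most $t^j$ distinct rows. The rank of $M_p$
over $\F_p$ is therefore at most $\sum_{j<Q_p}t^{2j}\le R$.
\end{proof}

For $u\in[t]^t$, let $K_u\defeq\{v:M_3(u,v)=1\}$, and note that $u\in K_u$. Define
\[Z\defeq\{z\in\F_2^n:\textrm{for some $u$, $z_u=1$ and $z_v=0$ for all
$v\in K_u\setminus\{u\}$}\}.\]
Clearly $0\notin Z$. For $x\in\{0,1\}^n$, define the hash value $h(x)\defeq M_3x$, where
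the product is computed over $\F_3$. The following lemma is the argument of~\cite{LS} in
the form that we need.

\begin{lemma}\label{lm:hash}
\begin{enumerate}
\item[(1)] The map $h$ takes at most $3^R$ values, and $h(x)\ne h(y)$ whenever $x+y\in Z$.
\item[(2)] If a subspace $V\subseteq\F_2^n$ is disjoint from $Z$, then $V^\perp$ contains
$k$ linearly independent vectors, each supported on one of the sets $K_u$. In particular,
$Z$ meets every subspace of co-dimension less than $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number of values is bounded by Lemma~\ref{lm:fw}. If $x+y\in Z$, then for some $u$ the
strings $x$ and $y$ differ at exactly one position of $K_u$. Thus
$h(x)_u-h(y)_u=\pm1$ in $\F_3$. This proves (1).

Suppose that $V\cap Z=\emptyset$. For each $u$, the projection of $V$ to $\F_2^{K_u}$ does
not contain the unit vector at $u$. By Proposition~\ref{prop:linear}(2), some
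$w^u\in V^\perp$ is supported on $K_u$ and has $w^u_u=1$. Let $W$ be the matrix with rows
$w^u$. By Lemma~\ref{lm:fw}, the entry-wise product of $W$ and $M_2$ is the identity. Rank
is submultiplicative under entry-wise products, so $n\le \rank_{\F_2}(W)\cdot R$. Hence $W$
has at least $k$ linearly independent rows.
\end{proof}

Both of our total functions use $Z$ only through the following device.

\begin{definition}\label{def:dir}
A {\em directory} is a part of the input that consists of $b$ {\em address blocks}
$a_1,\dots,a_b\in\F_2^n$ and $m$ {\em records} of $mb$ bits each, indexed by $\{0,1\}^b$.
The address {\em spells} $s\in\{0,1\}^b$ if $a_j=0$ whenever $s_j=0$, and $a_j\in Z$
whenever $s_j=1$. In that case the {\em content} of the directory is record $s$. If the
address spells no string, the directory has no content.
\end{definition}

Reading $O(mb)$ bits is enough to determine the content or to learn that there is none.
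Locating the content is much cheaper if no check is required.

\begin{lemma}\label{lm:locate}
With $O(bR)$ bits of communication, Alice and Bob can agree on the index of one record of a
directory, such that this record is the content whenever the directory has a content.
\end{lemma}
\begin{proof}
For each $j$, Alice sends the hash value of her share of $a_j$, at a cost of $2R$ bits. Bob
announces $s_j=0$ if his share has the same hash value, and $s_j=1$ otherwise. By
Lemma~\ref{lm:hash}(1), if the address spells a string, then that string is $s$.
\end{proof}

We call the record so chosen the {\em tentative content}. The parties know only where it
is, and they pay separately for each of its bits that they read. For a directory without a
content, the choice may depend on $x$ and $y$ and not just on $x+y$.

Parity queries, in contrast, can say little about a directory. Suppose that the input
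includes several directories, and let $J$ be the set of all their coordinates. Call one of
them {\em free} for a subspace $V$ of the input space if, for every $T\in\{0,1\}^{mb}$,
there is a vector of $V$ supported on $J$ in which that directory has content $T$.

\begin{lemma}\label{lm:free}
If $V$ has co-dimension at most $q$, then all but at most $q/k$ of the directories are free
for $V$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:linear}, for all but at most $q/k$ of the directories, the
projection $U$ of $V[J]$ to that directory has co-dimension less than $k$. Fix such a
directory and a string $T$. It is enough to find a vector of $U$ with content $T$.

The vectors of $U$ supported on the records form a subspace of co-dimension less than
$k\le m$. As there are $m$ records, Proposition~\ref{prop:linear}(3) gives an index $s$
such that this subspace projects onto all values of record $s$. Choose $v^0\in U$,
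supported on the records, whose record $s$ equals $T$. For each $j$ with $s_j=1$, the
vectors of $U$ supported on the address block $a_j$ form a subspace of co-dimension less
than $k$. By Lemma~\ref{lm:hash}(2), one of them, $v^j$, has $a_j\in Z$. In the sum of
$v^0$ and these vectors $v^j$, the address spells $s$ and the content is $T$.
\end{proof}

\section{The gap for parity decision tree complexity}\label{sec:depth}
\noindent In this section we construct the function of Theorem~\ref{thm:depth}. Its input
consists of $m$ {\em rows} $r_1,\dots,r_m\in\F_2^m$ and $m$ directories. Each record is
interpreted as a table $T=(T_1,\dots,T_m)$ of pointers in $[m]$. We write $r_j[\pi]$ for
bit $\pi$ of row $j$.

\begin{definition}\label{def:win}
An index $i\in[m]$ {\em wins} if $r_i=0$, directory $i$ has a content $T$, and
$r_j[T_j]=1$ for every $j<i$. The value of $f$ is $1$ if some index wins, and $0$
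otherwise.
\end{definition}

The function $f$ is total, and it is computable in polynomial time. Only the index of the
first zero row can win. Whether a given index wins is decided by reading $O(mb)$ bits.

\begin{lemma}\label{lm:depth-upper}
$C_\oplus(f)=O(mb)$ and $\dc(F)=O(mbR)$.
\end{lemma}
\begin{proof}
If no row is zero, a $1$ in each row certifies that $f=0$. Otherwise let $r_i$ be the first
zero row. The bits of $r_i$, and a $1$ in each earlier row, certify that no index other
than $i$ wins. Another $O(mb)$ bits determine whether $i$ wins.

The protocol first applies Lemma~\ref{lm:locate} to all $m$ directories, at a cost of
$O(mbR)$ bits. Let $T^i$ denote the tentative content of directory $i$. The parties then
run a tournament in which the initial champion is $m$. For $j=m-1,\dots,1$, with $i>j$ the
current champion, they read the pointer $T^i_j$ and then the bit $r_j[T^i_j]$.
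\begin{itemize}
\item If the bit is $1$, then $r_j\ne0$, so $j$ does not win. The champion stays.
\item If the bit is $0$, then $i$ does not win. Indeed, if it did, its directory would have
a content, that content would be $T^i$, and the bit would be $1$. The champion becomes $j$.
\end{itemize}
The tournament costs $O(mb)$ bits and eliminates every index except the last champion. The
parties check whether that index wins with a further $O(mb)$ bits.
\end{proof}

The lower bound combines Lemma~\ref{lm:free} with a parity argument in the spirit of Rivest
and Vuillemin~\cite{RV}.

\begin{lemma}\label{lm:depth-lower}
$D_\oplus(f)\ge mk/2$.
\end{lemma}
\begin{proof}
Suppose that a tree of depth $q<mk/2$ computes $f$. Write $(r,0)$ for the input with rows
$r=(r_1,\dots,r_m)$ and all directory bits $0$. Let $Y$ be the set of those $r$ with no
zero row. Since $|Y|=(2^m-1)^m$ is odd, some leaf is reached by an odd number of the inputs
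$(r,0)$ with $r\in Y$. This leaf is labeled $0$. The inputs reaching it form a coset $L$ of
a subspace $V$ of co-dimension at most $q$. Let $H\defeq\{r:(r,0)\in L\}$, so that
$|H\cap Y|$ is odd.

Let $B$ be the set of indices $i$ such that no $r\in H$ has $r_i$ as its first zero row. We
claim that
\begin{equation}\label{eqn:B}
|B|\le q/m.
\end{equation}
By the definition of $B$, an element $r\in H$ belongs to $Y$ if and only if $r_i\ne0$ for
all $i\notin B$. If $m|B|>q$, then by Proposition~\ref{prop:linear}(1), $V$ contains a
non-zero vector supported on the rows in $B$. Adding this vector preserves $H$ and leaves
the rows outside $B$ unchanged. It therefore splits $H\cap Y$ into pairs, which is
impossible. This proves~(\ref{eqn:B}).

By Lemma~\ref{lm:free}, at most $q/k$ directories are not free for $V$. Since
$q/m+q/k\le 2q/k<m$, there is an index $i\notin B$ whose directory is free. Take $r\in H$
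whose first zero row is $r_i$, and a table $T$ with $r_j[T_j]=1$ for all $j<i$. Take
$v\in V$, supported on the directories, in which directory $i$ has content $T$. The input
$(r,0)+v$ lies in $L$, and $i$ wins on it. This contradicts the label of the leaf.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:depth}}
Let $c$ be a sufficiently large constant multiple of $mbR$. By
Lemma~\ref{lm:depth-upper}, both $\dc(F)$ and $C_\oplus(f)$ are at most $c$.
By~(\ref{eqn:params}), $n\le c\le n\lambda(n)^{O(1)}$. Lemma~\ref{lm:depth-lower} now gives
\[D_\oplus(f)\ge\frac{n^2}{2R}\ge\frac{c^2}{\lambda(c)^{O(1)}}.\]
Letting $Q_3$ range over the large powers of $3$ gives infinitely many $c$.
\end{proofof}

\section{The gap for parity certificate complexity}\label{sec:cert}
\noindent To prove Theorem~\ref{thm:cert}, we need the difficulty to be concentrated at a
single input. We first describe a problem with two mutually exclusive types of witnesses. A
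short protocol will rule out one of the two types, while every subspace of moderate
co-dimension will contain inputs of both types. The use of rows attached to random sets
follows~\cite{BBGJK}.

\begin{lemma}\label{lm:sets}
There are sets $S_1,\dots,S_{m^2}\subseteq[m]$, each of size at most $2b+2$, such that
every $U\subseteq[m]$ of size $m/2$ contains $S_e$ for fewer than $m$ indices $e$.
\end{lemma}
\begin{proof}
Form each $S_e$ from $2b+2$ independent uniform elements of $[m]$. For a fixed $U$ and $m$
fixed indices, the corresponding sets all lie in $U$ with probability $2^{-(2b+2)m}$. There
are at most $2^m$ choices of $U$ and $2^{2bm}$ choices of the indices. The probability of
failure is thus at most $2^{-m}$.
\end{proof}

Fix such sets. An {\em instance} consists of $m$ rows $r_1,\dots,r_m\in\F_2^m$, of $m^2$
{\em flags} $\phi_e\in\F_2$, and of $m$ directories. Each record is now interpreted as a
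list of $m/2$ pairs $(\rho_1,\pi_1),\dots,(\rho_{m/2},\pi_{m/2})$ in $[m]\times[m]$.

\begin{definition}\label{def:witness}
An index $e\in[m^2]$ is a {\em $0$-witness} if $\phi_e=1$ and $r_j=0$ for all $j\in S_e$.
An index $i\in[m]$ is a {\em $1$-witness} if directory $i$ has a content, and this list
satisfies the following conditions:
\begin{enumerate}
\item[(1)] $\rho_1<\rho_2<\dots<\rho_{m/2}$;
\item[(2)] $r_{\rho_a}[\pi_a]=1$ for all $a$;
\item[(3)] $\phi_e=0$ for every $e$ such that $S_e$ is disjoint from
$\{\rho_1,\dots,\rho_{m/2}\}$.
\end{enumerate}
\end{definition}

No instance has witnesses of both types. If $e$ were a $0$-witness and $i$ a $1$-witness,
then by (2) the set $S_e$ would contain no $\rho_a$, and (3) would give $\phi_e=0$. A
claimed witness of either type can be checked by reading $O(mb)$ bits. For a $1$-witness,
this is because once (1) holds, condition (3) involves fewer than $m$ flags by
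Lemma~\ref{lm:sets}.

\begin{lemma}\label{lm:cert-upper}
There is a protocol of cost $O(mbR)$ that outputs a bit on every instance, and outputs
$\beta$ whenever the instance has a $\beta$-witness.
\end{lemma}
\begin{proof}
The parties locate the tentative lists of all directories, using $O(mbR)$ bits. They
maintain a set $A\subseteq[m]$ that contains every $1$-witness, and a set $P\subseteq[m]$
of indices of rows known to be non-zero. Initially $A=[m]$ and $P=\emptyset$. If $A$ ever
becomes empty, they stop and output $0$. Recall that the tentative list of a $1$-witness is
its content, so an index may be removed from $A$ as soon as its tentative list is seen to
violate Definition~\ref{def:witness}.

The first phase lasts while $|P|<m/2$. The parties take the least $i\in A$ and consider its
tentative list, which need not be sorted. Put $\rho_0\defeq0$ and
\[\psi(a)\defeq|\{j\in P:j\le\rho_a\}|-a,\qquad 0\le a\le m/2.\]
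Then $\psi(0)=0$ and $\psi(m/2)<0$. By bisection, reading $O(b)$ entries of the list, they
find an $a$ with $\psi(a-1)\ge0>\psi(a)$. For this $a$,
\begin{equation}\label{eqn:bisect}
|\{j\in P:j\le\rho_a\}|\le a-1\le|\{j\in P:j\le\rho_{a-1}\}|.
\end{equation}
If $\rho_a\le\rho_{a-1}$, they remove $i$ from $A$. Otherwise~(\ref{eqn:bisect}) shows that
$\rho_a\notin P$, and they read $r_{\rho_a}[\pi_a]$. If this bit is $1$ they add $\rho_a$
to $P$, and if it is $0$ they remove $i$ from $A$. Every step enlarges $P$ or shrinks $A$,
so this phase has at most $3m/2$ steps, each of cost $O(b^2)$.

When the second phase starts, $|P|=m/2$. By Lemma~\ref{lm:sets}, fewer than $m$ indices $e$
have $S_e\cap P=\emptyset$. The parties read their flags, and let $E$ be the set of those
with $\phi_e=1$. Every $0$-witness belongs to $E$. As long as $E$ and $A$ are both
non-empty, the parties take the least $e\in E$ and the least $i\in A$. They look for each
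$j\in S_e$ among the $\rho_a$ in the tentative list of $i$, by binary search, as if the
list were sorted.
\begin{itemize}
\item If some search finds $j=\rho_a$, they read $r_j[\pi_a]$. If the bit is $1$ they
remove $e$ from $E$, and if it is $0$ they remove $i$ from $A$.
\item If all searches fail, then the list is not sorted or it misses $S_e$. Since
$\phi_e=1$, it violates (1) or (3), and they remove $i$ from $A$.
\end{itemize}
This phase has at most $2m$ steps, each of cost $O(b^3)$. If $E$ is empty at the end, they
output $1$.

No witness is ever removed, so the output is as required. The total cost is
$O(mbR+mb^3)$, which is $O(mbR)$ by~(\ref{eqn:params}).
\end{proof}

\begin{lemma}\label{lm:cert-lower}
Every subspace $V$ of the space of instances with co-dimension $q<mk/2$ contains an
instance with a $0$-witness and an instance with a $1$-witness.
\end{lemma}
\begin{proof}
Note that $q<m^2/2$. So $V$ contains a non-zero vector supported on the flags. All its rows
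are zero, and any $e$ with $\phi_e=1$ is a $0$-witness.

The vectors of $V$ supported on the rows form a subspace of dimension greater than $m^2/2$.
A subspace of dimension $d$ projects onto some $d$ of its coordinates, and hence contains a
vector with at least $d$ ones. Thus some $v\in V$ is supported on the rows and has more
than $m/2$ non-zero rows. Let $T$ be a list that satisfies (1) and (2) of
Definition~\ref{def:witness} for $v$. Since $q/k<m$, Lemma~\ref{lm:free} gives a free
directory $i$. Take $v'\in V$, supported on the directories, in which directory $i$ has
content $T$. All flags of $v+v'$ are zero, so $i$ is a $1$-witness for $v+v'$.
\end{proof}

It remains to make the problem total, which we do with a cheat sheet~\cite{ABK}.

\begin{proofof}{Theorem~\ref{thm:cert}}
The input consists of $2b$ instances $z^1,\dots,z^{2b}$ and of $m^2$ {\em cells}, indexed
by $\beta\in\{0,1\}^{2b}$. Each cell holds $2b$ names, each an element of $[m^2]$. Call
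cell $\beta$ {\em valid} if, for every $a$, its $a$-th name is a $\beta_a$-witness for
$z^a$. Define $f$ to be $0$ if some cell is valid, and $1$ otherwise.

To compute $F$, the parties apply Lemma~\ref{lm:cert-upper} to each instance and obtain a
string $\beta$. No other cell can be valid. They read cell $\beta$ and check its $2b$ names
with $O(mb^2)$ bits. Thus $\dc(F)=O(mb^2R)$.

The all-zero instance has no witness, so $f(0)=1$. A coset containing $0$ is a subspace, so
let $V$ be any subspace of co-dimension less than $mk/2$. We show that $f$ is not constant
on $V$. The vectors of $V$ supported on the cells form a subspace of co-dimension less than
$m^2$. By Proposition~\ref{prop:linear}(3), it projects onto all values of some cell
$\beta$. For each $a$, Proposition~\ref{prop:linear}(1) and Lemma~\ref{lm:cert-lower} give
a vector $v^a\in V$, supported on instance $a$, that has a $\beta_a$-witness. Choose
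$v^0\in V$, supported on the cells, in which cell $\beta$ names these witnesses. Then cell
$\beta$ is valid in $v^0+v^1+\dots+v^{2b}$, and $f$ is $0$ there. Consequently
\[C^1_\oplus(f)\ge C_\oplus(f,0)\ge mk/2\ge n^2/(2R).\]
Taking $c$ to be a large constant multiple of $mb^2R$ and using~(\ref{eqn:params})
completes the proof.
\end{proofof}

\section{Partial functions and connection with sumsets}\label{sec:partial}
\noindent By Lemma~\ref{lm:hash}, telling $0$ from $Z$ takes $n^{1-o(1)}$ parity queries.
To prove Theorem~\ref{thm:partial}, we raise this to $(1-o(1))n$ by hashing in several
random bases.

\begin{lemma}\label{lm:bases}
There are an integer $d\le n/\lambda(n)^{\Omega(1)}$, a set $Z^*\subseteq\F_2^n$ that meets
every subspace of dimension $d$, and a map $h^*$ on $\F_2^n$ with $2^{O(R^2)}$ values, such
that $h^*(x)\ne h^*(y)$ whenever $x+y\in Z^*$.
\end{lemma}
\begin{proof}
If $v\in K_u$, then $t-\delta(u,v)\equiv-1\pmod{Q_3}$, so $u$ and $v$ agree in at least
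$Q_3-1$ positions. Hence
\[\kappa\defeq\max_u|K_u|\le\binom{t}{Q_3-1}t^{\,t-(Q_3-1)}\le\frac{n}{(Q_3-1)!}
\le\frac{n}{\lambda(n)^{\Omega(1)}}.\]
Let $d\defeq2\kappa+2b$. At most $n2^\kappa\le2^{d/2}$ vectors are supported on one of the
sets $K_u$.

Let $V$ be a uniformly random subspace of dimension $d$. Then $V^\perp$ is a uniformly
random subspace of co-dimension $d$, and it contains $k$ given linearly independent vectors
with probability at most $2^{-dk}$. By Lemma~\ref{lm:hash}(2),
\[\Pr(V\cap Z=\emptyset)\le(2^{d/2})^k\,2^{-dk}=2^{-dk/2}.\]

Now choose independent uniformly random invertible linear maps $L_1,\dots,L_{2R+1}$ of
$\F_2^n$. For a fixed $V$ of dimension $d$, all the subspaces $L_iV$ miss $Z$ with
probability at most $2^{-(2R+1)dk/2}<2^{-dn}$. There are at most $2^{dn}$ choices of $V$.
So for some choice of the maps, $Z^*\defeq\bigcup_iL_i^{-1}Z$ meets every subspace of
dimension $d$. By Lemma~\ref{lm:hash}(1), the map
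$h^*(x)\defeq(h(L_1x),\dots,h(L_{2R+1}x))$ has the stated properties.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:partial}}
Let $f(0)=0$, let $f=1$ on $Z^*$, and leave $f$ undefined elsewhere. Alice sends $h^*(x)$,
using $O(R^2)$ bits, and Bob outputs $1$ exactly when it differs from $h^*(y)$. In a parity
decision tree for $f$, the inputs reaching the same leaf as $0$ form a subspace disjoint
from $Z^*$. Its dimension is less than $d$, so the depth exceeds $n-d$.
\end{proofof}

If $A$ is a largest fiber of $h^*$, then $A+A$ is disjoint from $Z^*$. This gives the
following.

\begin{corollary}\label{cor:sumset}
For infinitely many $n$, there is a set $A\subseteq\F_2^n$ of density $2^{-n^{o(1)}}$ such
that every subspace contained in $A+A$ has dimension $o(n)$.
\end{corollary}

For comparison, the classical sets whose sumsets avoid large subspaces are Hamming balls,
the analogue of Ruzsa's niveau sets~\cite{Ruzsa,Green}. At the density above, their sumsets
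still contain subspaces of co-dimension $n^{1/2+o(1)}$.

Sections~\ref{sec:depth} and~\ref{sec:cert} depend on $Z$ only through the length of the
hash and the co-dimension up to which $Z$ meets all subspaces. The following conjecture
would therefore allow $\lambda(c)$ to be replaced by $\log c$ in the bounds of
Theorems~\ref{thm:depth} and~\ref{thm:cert}.

\begin{conjecture}\label{conj:polylog}
For infinitely many $n$, there are a set $Z\subseteq\F_2^n$ that meets every subspace of
co-dimension at most $n/\log^{O(1)}n$, and a map $h$ from $\F_2^n$ to strings of length
$\log^{O(1)}n$, such that $h(x)\ne h(y)$ whenever $x+y\in Z$.
\end{conjecture}

\end{document}
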